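\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,mathtools}
\usepackage[margin=1.1in]{geometry}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}{Proposition}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{definition}{Definition}[section]
\newtheorem{remark}{Remark}[section]
\numberwithin{equation}{section}
\newcommand{\T}{\mathbb T}
\newcommand{\R}{\mathbb R}
\newcommand{\bo}{\bar\omega}
\newcommand{\eps}{\varepsilon}
\newcommand{\F}{\mathcal F}
\DeclareMathOperator{\sgn}{sgn}

\title[Non-uniqueness from power-law shear flows]{Non-uniqueness for the 2D Euler equations from singular steady states of power-law type}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that a steady shear flow on the torus whose vorticity equals $|y|^{-s}$ near the line $y=0$, with $s>0$ small, is the initial datum of a second, non-stationary solution of the unforced Euler equations. This solution is a strong limit of smooth solutions, conserves energy, and has vorticity in $L^p$ for all $p<1/s$. Unlike earlier examples of non-uniqueness with such integrability, the datum contains no prepared hierarchy of vortices. We first derive an equipartition principle for perturbations of the layer. We then use it to show that small-scale motion always excites a longer Kelvin--Helmholtz wave.
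\end{abstract}
\maketitle

\section{Introduction}

We consider an ideal incompressible fluid on $\T^2=(\R/2\pi\mathbb Z)^2$, with velocity $u$ and vorticity $\omega$:
\begin{equation}\label{euler}
\omega_t+u\cdot\nabla\omega=0,\qquad \operatorname{div}u=0,\qquad \partial_xu_2-\partial_yu_1=\omega .
\end{equation}
By Yudovich's theorem \cite{Yud}, bounded vorticity determines the solution uniquely. Singular steady states are natural places to look for ill-posedness just outside this class. With this motivation, Elgindi and Huang \cite{EH} constructed steady states near the Bahouri--Chemin patch \cite{BC} whose vorticity blows up like a power of the distance to a line, and Huang and Zhang \cite{HZ} determined their sharp regularity. Those papers concern the stationary problem. Here we ask whether a power singularity along a line can, by itself, destroy uniqueness for \eqref{euler}.

Non-uniqueness with $L^p$ vorticity was proved by Vishik \cite{Vis} in the presence of a force. Without a force, convex integration reaches exponents $p$ close to $1$ \cite{BCK}. It also applies to power-law vortices \cite{Men}, but the resulting solutions are not known to keep their vorticity in $L^p$. The unforced problem for arbitrary finite $p$ was recently settled by Choi \cite{Choi}, Coiculescu \cite{Coi}, and Hou, Qin, Song and Zhang \cite{HQSZ}; see \cite{HQSZ} for further related work. In these constructions the datum is an infinite array of unstable quadrupoles or rings, placed at widely separated scales so that each one triggers the next. In \cite{Coi} the array is a steady state.

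It has long been expected that no such preparation is needed. Lorenz \cite{Lor} predicted that, in a flow whose smaller scales have sufficiently short time scales, an arbitrarily small disturbance reaches the large scales in a bounded time. This is now called the real butterfly effect \cite{PDS}. It is observed numerically for vortex sheets \cite{TBM}, where Kelvin--Helmholtz rolls of increasing size appear spontaneously. We prove it for shear layers that are only slightly more singular than Couette flow.

\subsection{Main Results}

\begin{definition}
Let $0<s<1$. A \emph{power-law layer of order $s$} is a steady state $\bar u=(U(y),0)$ on $\T^2$ whose vorticity $\bo=-U'$ is locally Lipschitz away from $y=0$ and satisfies, for some $r_0\in(0,1]$,
\[
\bo(y)=|y|^{-s}\qquad\text{for }0<|y|\le r_0 .
\]
\end{definition}

After a Galilean change of frame we assume $U(0)=0$. All solutions below have the same mean velocity as $\bar u$.

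\begin{theorem}[Non-uniqueness]\label{main1}
There is an absolute constant $s_0>0$ with the following property. Let $\bar u$ be any power-law layer of order $s\le s_0$. Then \eqref{euler} has a global weak solution $u$ with $u(0)=\bar u$ such that:
\begin{enumerate}
\item $\omega\in C([0,\infty);L^p(\T^2))$ for all $p<1/s$, and $\omega$ is a limit of smooth solutions in this space, locally uniformly in time;
\item the energy is conserved, and $\omega(t)$ is a rearrangement of $\bo$ for every $t$;
\item for some $P,T_*>0$, we have $\int_0^t\|u-\bar u\|_{L^2}^2\,dt'\ge t^P$ for all $t\in[0,T_*]$.
\end{enumerate}
In particular, $u$ and $\bar u$ are distinct solutions with the same initial datum.
\end{theorem}

Theorem \ref{main1} follows from a statement about smooth solutions.

\begin{theorem}[Butterfly effect]\label{main2}
Let $\bar u$ be as above, let $A\ge100$, and put $P=4(A+6)/s$. There are $\beta\in C_c^\infty(\R^2)$ of mean zero and $T_*,n_0>0$ such that the following holds. Let $n\ge n_0$ be an integer, and let $\Omega(y)$ be any mean-zero trigonometric polynomial with $\|\Omega-\bo\|_{L^4}\le n^{-A}$. Then the smooth solution with
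\begin{equation}\label{data}
\omega(x,y,0)=\Omega(y)+n^{-A}\beta(nx,ny)
\end{equation}
satisfies
\[
\int_0^t\|u-\bar u\|_{L^2}^2\,dt'\ge t^P\qquad\text{for }n^{-s/2}\le t\le T_* .
\]
\end{theorem}

Without the bump in \eqref{data}, the solution is steady and stays within $O(n^{-A})$ of $\bar u$. The bump has diameter $O(1/n)$ and tends to zero in $C^m$ for every $m<A$. Nevertheless, its effect at time $T_*$ is bounded below independently of $n$.

\begin{remark}
For any finite $p$ we may take $s<1/p$, while the endpoint $s=0$ is covered by Yudovich's theorem. By time scaling and reflection, Theorem \ref{main1} also holds when $\bo=c|y|^{-s}$ near $y=0$, for any $c\ne0$. Waiting at $\bar u$ for an arbitrary time gives a continuum of solutions.
\end{remark}

\begin{remark}
The singularity here is even across the line. That of the states in \cite{EH,HZ} is odd, and our theorem does not cover them: in the odd case the coefficient $\mu$ below vanishes by symmetry for the sinuous wave. We do not claim that $s_0$ or $P$ is optimal.
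\end{remark}

\subsection{The Key Method: Equipartition and a Signed Forcing}

The layer has an unstable wave at each large wavenumber $k$, with growth rate $\kappa k^s$. The difficulty is to show that this wave is excited. By the time it matters, the shorter waves have rolled up, and we have no description of their motion. Their total effect on the long wave could conceivably be zero.

We exclude this without following the small scales. Rescale so that $k=1$, and let $V$ be the velocity perturbation. If $V$ is concentrated near one point of the layer, then its contribution to the growing wave is, to leading order,
\begin{equation}\label{seed}
2\mu\int_0^\infty e^{-\kappa t}\,\|V_2(t)\|_{L^2}^2\,dt,\qquad \mu\ne0 .
\end{equation}
This expression has a sign. Two further facts make it usable.

The first is an \emph{equipartition principle}: for small $s$, the normal component $V_2$ carries a fixed fraction of the perturbation energy, however complicated the motion is. The second is that the perturbation does stay concentrated. This needs proof, because the layer is unstable at all small scales everywhere along its length. We show that its level curves remain Gevrey regular away from the initial bump.

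Passing to the limit in a vanishing finest-scale perturbation, and measuring its effect by an exponentially weighted time integral, are features of \cite{Choi,Coi,HQSZ}. In those works the forcing is computed from the explicit dynamics of the building blocks. Here that computation is replaced by \eqref{seed}. The equipartition principle combines Arnold's energy--Casimir functional \cite{Arn} with a symmetrization of the Biot--Savart kernel of the kind used by Delort \cite{Del}. The regularity estimate is a local relative of the analytic theory of vortex sheets \cite{SSBF}, and uses powers of a cutoff function as in \cite{Kato}.

\subsection{Notations}
\begin{itemize}
\item We assume $s\le1/20$ and write $\alpha=1-s$. Near $y=0$, $U$ equals $U_\infty(y):=-\sgn(y)|y|^\alpha/\alpha$.
\item $\nabla^\perp=(-\partial_y,\partial_x)$. On a torus, $|x|$ and $|y|$ denote distances to $0$.
\item $\|\cdot\|_p$ is the spatial $L^p$ norm, and $\|\cdot\|=\|\cdot\|_2$.
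\item $\zeta$ is a smooth even cutoff with $0\le\zeta\le1$, equal to $1$ on $[-\frac12,\frac12]$ and supported in $(-1,1)$.
\item $C_0$ denotes absolute constants. The constants $C,c>0$ may depend on $s,\bo,A$, but not on $n$, $\Omega$ or $k$.
\item $F,\kappa,\mu$ are the adjoint wave profile and the constants in Lemma \ref{mode}.
\item $\beta=\partial_x^5\beta_0$, where $\beta_0\ge0$ is nonzero, of Gevrey class $5/4$, and supported in a small disc about the origin on which $\operatorname{Re}(e^{ix}F(y))>0$.
\end{itemize}

\subsection{Organization of the Paper}
Section \ref{sec:equi} proves the equipartition principle. Section \ref{sec:lam} propagates the regularity of the level curves. Section \ref{sec:proof} derives \eqref{seed} and proves both theorems. The Appendix contains the construction of the wave and two auxiliary facts.

\section{The equipartition principle}\label{sec:equi}

Let $u$ be the solution in Theorem \ref{main2}, and set
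\[
a=n^{-A},\qquad v=u-\bar u=\nabla^\perp\phi,\qquad N(t)=\int_0^t\|v\|^2\,dt',\qquad R(t)^2=a^2+tN(t),
\]
where $\phi$ has mean zero. Our goal in this section is the following.

\begin{proposition}[Equipartition]\label{equi}
If $s\le s_0$, there is $T_0>0$, independent of $n$ and $\Omega$, such that
\[
\|v(t)\|^2\le4\|v_2(t)\|^2+CR(t)^2\qquad\text{for }t\le T_0 .
\]
\end{proposition}

\subsection{The Equations Satisfied by the Perturbation}

For a divergence-free field $v$ with vorticity $w$,
\begin{equation}\label{pointwise}
wv_1=\partial_x(v_1v_2)+\tfrac12\partial_y(v_2^2-v_1^2),\qquad
wv_2=\tfrac12\partial_x(v_2^2-v_1^2)-\partial_y(v_1v_2).
\end{equation}
Hence $\Delta\phi_t=\partial_{xy}(u_1^2-u_2^2-U^2)+(\partial_{yy}-\partial_{xx})(u_1u_2)$, and so $\|\phi_t\|\le C\|v\|$ as long as $u$ is bounded by $C$. Inserting $u=\bar u+v$, we get for $\chi\in C^1_tW^{2,4}$
\begin{equation}\label{weak}
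\frac d{dt}\int\chi\Delta\phi=\int\phi\,\big(\Delta\chi_t+U\Delta\chi_x+2U'\chi_{xy}\big)+Q_\chi(v),
\end{equation}
where
\[
Q_\chi(v)=\int\chi_{xy}(v_1^2-v_2^2)+(\chi_{yy}-\chi_{xx})v_1v_2 .
\]
The velocity form of the equation is $v_t+u\cdot\nabla v+(U'v_2,0)+\nabla\Pi=0$, which gives
\begin{equation}\label{energy}
\frac12\frac d{dt}\|v\|^2=\int\bo\,v_1v_2 .
\end{equation}

Let $b(x,y,t)$ be the initial height of the particle located at $(x,y)$ at time $t$. Thus $b$ is transported, and $y-b$ is periodic with $(\partial_t+u\cdot\nabla)(y-b)=v_2$. Put
\[
\varpi=\bo(b)-\bo(y).
\]

\begin{lemma}[Basic bounds]\label{basic}
For all $t\ge0$,
\[
\|v\|_{W^{1,4}}\le C,\qquad \|\Delta\phi-\varpi\|_4\le Ca,\qquad \|\phi\|+\|y-b\|\le CR,\qquad \|\varpi\|_4\le C\|y-b\|_\infty^{1/10}.
\]
\end{lemma}

\begin{proof}
The functions $\omega$ and $\Delta\phi-\varpi=\omega-\bo(b)$ are transported. This gives the first two bounds, and in particular $\|u\|_\infty\le C$. The third follows by integrating the equations for $\phi$ and $y-b$ in time.

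For the last bound we may assume $\vartheta:=\|y-b\|_\infty\le1$. Where $|y|\ge2\sqrt\vartheta$, we have $|\varpi|\le C\vartheta^{(1-s)/2}$. On the remaining set both $|y|$ and $|b|$ are at most $3\sqrt\vartheta$. There, by area preservation, $\bo(y)$ and $\bo(b)$ have $L^4$ norm at most $C\vartheta^{(1-4s)/8}$.
\end{proof}

\subsection{The Energy--Casimir Density}

For a periodic function $\xi\in W^{1,4}(\T)$, define
\[
B_\xi=\int_b^y\xi(r)\big(\bo(b)-\bo(r)\big)\,dr,\qquad B=B_{-U}.
\]
These functions vanish at $t=0$. Differentiating along trajectories and using \eqref{pointwise} and Lemma \ref{basic}, we obtain
\begin{equation}\label{Bxi}
\frac d{dt}\int B_\xi=\int\xi\varpi v_2=\int\xi'v_1v_2+O\big(a\|\xi\|_\infty\|v\|\big).
\end{equation}
If $\xi$ is odd on $[-r_0,r_0]$ and $|y|,|b|\le r_0$, the integrand in $B_\xi$ is odd. Therefore
\begin{equation}\label{fold}
B_\xi=\int_{|b|}^{|y|}\xi(r)\big(|b|^{-s}-r^{-s}\big)\,dr,\qquad B\ge0,\qquad |B_\xi|\le B\sup_{(0,r_0]}\Big|\frac\xi U\Big|.
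\end{equation}

Choose $T_0$ so that $|y-b|\le r_0/16$ for $t\le T_0$. Then $|B|\le C|y-b|^2$ for $|y|\ge r_0/2$. Comparing \eqref{energy} with \eqref{Bxi} for $\xi=-U$ gives
\begin{equation}\label{arnold}
\int_{|y|\le r_0/2}B\le\frac12\|v\|^2+CR^2\qquad\text{for }t\le T_0 .
\end{equation}

The density $B$ controls a large excess of vorticity linearly, and everything else quadratically with a small constant.

\begin{lemma}\label{split}
For $0<|y|,|b|\le r_0$, let $f=(\varpi-4s|y|^{-s})_+$ and $g=\varpi-f$. Then
\[
|y|^{2-s}f\le16B,\qquad y^2g^2\le C_0sB,\qquad |g|\le|y|^{-s}.
\]
\end{lemma}

\begin{proof}
The last bound is immediate. By homogeneity we may take $|y|=1$ and $|b|=\ell$, so that $\varpi=\ell^{-s}-1$.

If $\ell\ge1$, then $f=0$ and $|g|\le s\log\ell\le C_0s\ell^{-s}(\ell-1)$. We use $r^{-s}-\ell^{-s}\ge s\ell^{-1-s}(\ell-r)$ on $[\frac{1+\ell}2,\ell]$ to get $B\ge\frac s{16}\ell^{-2s}(\ell-1)^2$. The claim follows.

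If $\ell<1$, convexity gives $\ell^{-s}-r^{-s}\ge\varpi/2$ on $[\frac{1+\ell}2,1]$, so $B\ge\varpi(1-\ell)/8$. For $\ell\ge\frac12$ we have $\varpi\le4s(1-\ell)$, so $f=0$ and $g^2\le32sB$. For $\ell<\frac12$ we have $f\le\varpi\le16B$ and $g^2\le4s\varpi\le64sB$.
\end{proof}

\subsection{An Anisotropy Inequality}

\begin{lemma}\label{aniso}
Let $\psi\in W^{2,4}(\T\times\R)$ satisfy $\Delta\psi=f+g$, where $\psi,f,g$ have compact support, $f\ge0$, and $|g|\le2|y|^{-s}$. Then for $0<\theta<1$,
\[
\|\psi_y\|^2-\|\psi_x\|^2\le\theta\int|y|^{2-s}f+\frac{C_0}\theta\|yg\|\big(\|\nabla\psi\|+\|yg\|\big).
\]
\end{lemma}

\begin{proof}
Write $\mathcal A(\psi)$ for the left-hand side.

\textbf{Step 1: projecting $g$ onto the line.} Let $\sigma(x)=\int g\,dy$. Define $G=\int_y^\infty g$ for $y>0$ and $G=-\int_{-\infty}^yg$ for $y<0$. Then $g=\sigma\delta_{y=0}-\partial_yG$, and Hardy's inequality gives $\|G\|\le2\|yg\|$.

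Let $\psi_1=\psi+\Delta^{-1}\partial_yG$. Then $\Delta\psi_1=\nu:=f+\sigma\delta_{y=0}$, a measure of total mass zero, and $\|\nabla(\psi_1-\psi)\|\le\|G\|$. Hence
\[
\mathcal A(\psi)\le\mathcal A(\psi_1)+C_0\|yg\|(\|\nabla\psi\|+\|yg\|).
\]

\textbf{Step 2: positivity.} The Green's function of the cylinder is $\Gamma=\frac1{4\pi}\log(\cosh y-\cos x)$, and
\[
2y\,\partial_y\Gamma=|y|\,\mathcal P_{|y|}(x)\ge0,
\]
where $\mathcal P$ is the periodic Poisson kernel. For smooth $\nu$, integration by parts and symmetrization give
\[
\mathcal A(\psi_1)=-2\int y\,\nu\,\partial_y\psi_1=-\frac12\iint|y-y'|\,\mathcal P_{|y-y'|}(x-x')\,d\nu\,d\nu'.
\]
The kernel is locally bounded and continuous off the diagonal, and our $\nu$ has no atoms. The identity between the two outer expressions therefore extends to $\nu$ by mollification.

The interaction of $f$ with itself is nonpositive, and that of $\sigma\delta_{y=0}$ with itself is zero. With $H=\mathcal P_{|y|}*|\sigma|$, we conclude that
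\[
\mathcal A(\psi_1)\le\int|y|Hf\le\theta\int|y|^{1+\alpha}f+\int\Psi f,\qquad \Psi=\big(|y|H-\theta|y|^{1+\alpha}\big)_+ .
\]

\textbf{Step 3: estimate of $\Psi$.} Let $J(x)=\int y^2g^2\,dy$. For every $r>0$, splitting the integral at $|y|=r$ gives $|\sigma|\le C_0r^\alpha+C_0(J/r)^{1/2}$. Optimizing in $r$, we get $|\sigma|^{2+1/\alpha}\le C_0J$.

Let $\sigma^*$ be the Hardy--Littlewood maximal function of $\sigma$. Then $H\le\sigma^*$, and $|y||\nabla H|\le C_0H$ by Harnack's inequality. Where $\Psi>0$, we therefore have $|y|\le(\sigma^*/\theta)^{1/\alpha}$ and $|\nabla\Psi|+|\Psi/y|\le C_0\sigma^*$. By the maximal theorem,
\[
\|\nabla\Psi\|^2+\|\Psi/y\|^2\le C_0\theta^{-1/\alpha}\int(\sigma^*)^{2+1/\alpha}dx\le C_0\theta^{-2}\|yg\|^2 .
\]
Since $\int\Psi f=-\int\nabla\psi\cdot\nabla\Psi-\int g\Psi$, the lemma follows.
\end{proof}

\begin{proof}[Proof of Proposition \ref{equi}]
Let $\tilde\phi=\Delta^{-1}\varpi$, $\rho=\zeta(2y/r_0)$ and $\psi=\rho\tilde\phi$. We regard $\psi$ as a function on $\T\times\R$. With $f,g$ from Lemma \ref{split},
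\[
\Delta\psi=\rho f+(\rho g+g_1),\qquad g_1=2\rho'\tilde\phi_y+\rho''\tilde\phi .
\]
By Lemma \ref{basic}, $\|g_1\|_\infty\le C\|\varpi\|_4\le1$ after decreasing $T_0$.

For $|y|\ge r_0/8$ we have $|\varpi|\le C|y-b|$. The Caccioppoli inequality and Lemma \ref{basic} then give $\|\nabla\tilde\phi\|_{L^2(|y|\ge r_0/4)}\le CR$. Consequently $\|g_1\|+\|\nabla\psi-\nabla\phi\|\le CR$. By Lemma \ref{split} and \eqref{arnold},
\[
\int|y|^{2-s}\rho f\le8\|v\|^2+CR^2,\qquad \|y(\rho g+g_1)\|^2\le C_0s\|v\|^2+CR^2 .
\]
Lemma \ref{aniso} with $\theta=1/100$ yields
\[
\|v_1\|^2-\|v_2\|^2\le\big(\tfrac14+C_0\sqrt s\big)\|v\|^2+CR^2 .
\]
Fix $s_0\le1/20$ with $C_0\sqrt{s_0}\le\frac14$. The proposition follows from $\|v\|^2=2\|v_2\|^2+(\|v_1\|^2-\|v_2\|^2)$.
\end{proof}

\section{Propagation of laminar regions}\label{sec:lam}

The next result is local. It uses only an $L^4$ bound for the vorticity profile, and is therefore uniform as the profile becomes singular. In this section, constants depend only on $h,L,\tau,M_0$.

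\begin{proposition}\label{laminar}
Let $0<h\le L\le1$, $\tau\ge1$ and $M_0>0$. Put
\[
\mathcal R=[-L,L]\times[-2h,2h],\qquad \mathcal R'=[-\tfrac L4,\tfrac L4]\times[-\tfrac h8,\tfrac h8].
\]
There are $\vartheta,C>0$ such that the following holds. Let $u$ solve \eqref{euler} on a square torus of side at least $2\pi$, with initial vorticity of Gevrey class $5/4$, and let $b$ be the initial height. Assume that $\omega(0)=\Omega(y)$ on $\mathcal R$, with $\|\Omega\|_{L^4(-h,h)}\le M_0$, and that for $t\le\tau$
\[
\|u_1\|_{L^\infty(\mathcal R)}\le\frac L{4\tau},\qquad \|u_2\|_\infty\le\vartheta,\qquad \|\partial_xu\|_{L^4(\mathcal R)}\le\vartheta .
\]
Then for all $t\le\tau$ and $0<\eps<\frac12$,
\[
\|\partial_xu_2\|_{L^2(\mathcal R')}\le C|\log\eps|^8\big(\|u_2\|_{L^2(\mathcal R)}+\|y-b\|_{L^2(\mathcal R)}\big)+C\eps .
\]
\end{proposition}

\subsection{The Equations Satisfied by the Level Curves}

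We work in the variables $(x,b)$, on the shrinking rectangles
\[
D_t=\{d>0\},\qquad d(x,b,t)=1-\max\Big(\frac{|x|}L,\frac{|b|}h\Big)-\frac t{2\tau}.
\]
We may assume $\vartheta\tau\le h/8$, so that $|y-b|\le h/8$. Along any particle path in $D_t$, the function $d$ decreases at a rate of at least $1/(4\tau)$. All particles in $D_t$ therefore come from $D_0$, and $\omega=\Omega(b)$ there.

As long as $\partial_yb>0$ at all points with $d\ge0$, the level curves are graphs $y=b+\eta(x,b,t)$ over $\overline{D_t}$. Write
\[
p=\eta_x,\qquad q=\eta_b,\qquad u(x,b+\eta,t)=(\hat U(b)+w_1,\,w_2),\qquad \hat U'=-\Omega .
\]
The divergence and curl of $u$ become
\begin{equation}\label{divcurl}
\begin{aligned}
\partial_xw_1+\partial_bw_2&=-p\Omega-q\,\partial_xw_1+p\,\partial_bw_1,\\
\partial_xw_2-\partial_bw_1&=q\Omega-q\,\partial_xw_2+p\,\partial_bw_2 .
\end{aligned}
\end{equation}
Differentiating $\eta_t+(\hat U+w_1)\eta_x=w_2$ and using the first equation gives
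\begin{equation}\label{pq}
p_t+\partial_x\big((\hat U+w_1)p\big)=\partial_xw_2,\qquad q_t+\partial_x\big((\hat U+w_1)q\big)=-\partial_xw_1 .
\end{equation}

Let $\gamma_j=K^j(j!)^{3/2}$, with $K\ge1$ to be chosen. Since $\binom jl\ge2^{\min(l,j-l)}$,
\begin{equation}\label{conv}
\sum_{l=0}^j\binom jl\gamma_l\gamma_{j-l}\le C_0\gamma_j .
\end{equation}
Define
\[
M(t)=\sup_{j\ge0}\frac{\|d^j\partial_x^j(p,q)\|_{L^\infty(D_t)}}{\gamma_j},\qquad
W_j=\|d^j\nabla\partial_x^jw\|_{L^4(D_t)},\qquad W=\sup_{j\ge0}\frac{W_j}{\gamma_j}.
\]
By Lemma \ref{gevrey} and the implicit function theorem, $\eta$ and $w$ are of Gevrey class $5/4<3/2$. The quotients above thus tend to zero as $j\to\infty$, locally uniformly in time. Hence $M$ and $W$ are finite and $M$ is continuous. Also $M(0)=0$.

\subsection{The Elliptic Estimate}

\begin{lemma}\label{elliptic}
One can fix $K$ and $\delta_0\in(0,\frac12)$ such that, if $M\le\delta_0$, then $W\le C(M+\vartheta)$ and
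\begin{equation}\label{morrey}
d^{j+1/2}|\partial_x^{j+1}w|\le C(j+1)^{3/4}\gamma_j(M+\vartheta)\qquad\text{in }D_t,\quad j\ge0 .
\end{equation}
\end{lemma}

\begin{proof}
We have $\partial_yu=(\partial_xu_2-\Omega(b),-\partial_xu_1)$. The chain rule gives $|\nabla w|\le C|\partial_xu|+CM|\Omega|$, so $W_0\le C(M+\vartheta)$.

For $j\ge1$, the field $d^j\partial_x^jw$ vanishes on $\partial D_t$. Extend it by zero and apply the Calder\'on--Zygmund inequality to its divergence and curl. By \eqref{divcurl} and \eqref{conv},
\[
W_j\le C\gamma_j(M+MW)+CjW_{j-1},
\]
with $C$ independent of $K$. Since $j\gamma_{j-1}\le\gamma_j/K$, we get $W\le W_0+CM+C(M+K^{-1})W$. Taking $K$ large and $\delta_0$ small proves the first claim.

Given a point of $D_t$, consider the disc about it of radius $r=hd/(4(j+1)^{3/2})$. On this disc, $d^j$ and $d^{j+1}$ vary by bounded factors. Morrey's inequality gives, at the center,
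\[
d^j|\partial_x^{j+1}w|\le C\big(r^{-1/2}W_j+r^{1/2}d^{-1}W_{j+1}\big)\le Cd^{-1/2}(j+1)^{3/4}\gamma_jW .\qedhere
\]
\end{proof}

\subsection{Proof of Proposition \ref{laminar}}

\textbf{Step 1: $M$ stays small.} We argue on a time interval on which the graph representation holds and $M\le\delta_0$. Let $z$ be $p$ or $q$. Apply $\partial_x^j$ to \eqref{pq}, and use \eqref{morrey}, \eqref{conv} and $\binom{j+1}{l+1}=\frac{j+1}{l+1}\binom jl$. This gives
\[
\big|\big(\partial_t+(\hat U+w_1)\partial_x\big)\partial_x^jz\big|\le C\gamma_jd^{-j-1/2}(M+\vartheta)\big[(j+1)^{3/4}+(j+1)M\big].
\]
We integrate backwards along a particle path from a point of $D_t$ with weight $d$. At time $t'$ the weight is at least $d+\lambda$, where $\lambda=(t-t')/(4\tau)$. Uniformly in $j\ge0$ and $d\in(0,1]$,
\[
\frac{(j+1)^{3/4}d^j}{(d+\lambda)^{j+1/2}}\le C\lambda^{-3/4},\qquad \int_0^{1/4}\frac{(j+1)d^j}{(d+\lambda)^{j+1/2}}\,d\lambda\le C .
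\]
The first bound follows from $(j+1)^{3/4}(1-\theta)^j\le C_0\theta^{-3/4}$ with $\theta=\lambda/(d+\lambda)$. Thus $\overline M(t)=\sup_{t'\le t}M(t')$ satisfies
\[
\overline M(t)\le C\int_0^t(t-t')^{-3/4}\big(\overline M(t')+\vartheta\big)\,dt'+C\overline M(t)\big(\overline M(t)+\vartheta\big).
\]
After decreasing $\delta_0$ and $\vartheta$, we absorb the last term. The singular Gronwall inequality then gives $M\le C\vartheta$, which is less than $\delta_0/2$ for small $\vartheta$. Since $\partial_yb=1/(1+q)$, the graph representation persists as well. By continuity, these bounds hold on all of $[0,\tau]$.

\textbf{Step 2: interpolation.} On $S=\{|x|\le L/4,\ |b|\le h/4\}$ we have $d\ge\frac14$. There, $|\partial_x^j\eta|+|\partial_x^jw|\le C^j(j!)^{3/2}$ for $j\ge1$. We apply Lemma \ref{bernstein} for each fixed $b$. With all norms taken over $S$,
\begin{align*}
\|\partial_xw_2\|+\|p\|&\le C|\log\eps|^4(\|w_2\|+\|\eta\|)+C\eps,\\
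\|p\|_\infty^2&\le C|\log\eps|^8\|\eta\|_\infty^2+C\eps .
\end{align*}
Moreover $\|\eta\|_\infty^2\le C\|\eta\|$, because $\eta$ is bounded and Lipschitz in two variables. Finally, the chain rule and the formula for $\partial_yu$ give
\[
(1+p^2)\,\partial_xu_2=\partial_xw_2+p\,\partial_xw_1+p^2\Omega .
\]
The image of $S$ contains $\mathcal R'$ and is contained in $\mathcal R$, and the Jacobian $1+q$ lies in $[\frac12,\frac32]$. The proposition follows. \qed

\section{Spontaneous growth of the layer}\label{sec:proof}

We return to the solution of Theorem \ref{main2}. For an integer $k$, we rescale to the torus of side $2\pi k$:
\[
V=\nabla^\perp\Phi=k^\alpha v\Big(\frac xk,\frac yk,\frac t{k^s}\Big),\qquad U_k=k^\alpha U\Big(\frac yk\Big),\qquad b_k=k\,b\Big(\frac xk,\frac yk,\frac t{k^s}\Big).
\]
This is a symmetry of \eqref{euler}. We have $U_k=U_\infty$ for $|y|\le r_0k$, and $|U_k'|\le C|y|^{-s}$ everywhere. Also
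\[
\|V(t)\|^2=k^{4-2s}\|v(t/k^s)\|^2,\qquad \int_0^t\|V\|^2\,dt'=k^{4-s}N(t/k^s).
\]

\subsection{The Amplitude of the Growing Wave}

For $k\ge2/r_0$, let
\[
\chi=e^{ix-\kappa t}F(y)\,\zeta\Big(\frac y{r_0k}\Big),\qquad \Theta=e^{ix-\kappa t}\zeta(y),\qquad
\F_k(t)=\int\chi\Delta\Phi-\frac\mu\kappa\int\Theta|V|^2 .
\]
The first term of $\F_k$ is the amplitude of the growing wave, discounted by its linear growth. The second term is chosen to cancel the singular part of $Q_\chi$. By Lemma \ref{basic},
\begin{equation}\label{final}
|\F_k(t)|\le Ck^4e^{-\kappa t}.
\end{equation}

\begin{lemma}[Signed forcing]\label{signed}
With $m(y)=\min(1,|y|^{1/2})$,
\[
\Big|\F_k'-2\int\Theta\,(\mu V_2^2+V_1V_2)\Big|\le Ce^{-\kappa t}\Big(\|mV\|\|V\|+\|V\|_\infty\|V\|^2+e^{-ck}\Big).
\]
\end{lemma}

\begin{proof}
Write $E$ for any term bounded by the right-hand side, and let $Z=U_\infty+i\kappa$. Without the cutoff in $\chi$, the linear operator in \eqref{weak} gives
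\[
ie^{ix-\kappa t}\big(Z(F''-F)+2Z'F'\big)=0
\]
by Lemma \ref{mode}. The cutoff contributes $O(e^{-\kappa t-ck})$. Up to the same error,
\[
\chi_{xy}=ie^{ix-\kappa t}F',\qquad \chi_{yy}-\chi_{xx}=e^{ix-\kappa t}\big(2F-2U_k'F'/Z\big).
\]
Near $y=0$ we have $F=1+O(|y|)$, $F'=i\mu+O(|y|^\alpha)$ and $F'/Z=\mu/\kappa+O(|y|^\alpha)$. Since $\alpha-s\ge\frac12$,
\begin{equation}\label{s1}
\frac d{dt}\int\chi\Delta\Phi=\int\Theta\Big(-\mu(V_1^2-V_2^2)+2V_1V_2-\frac{2\mu}\kappa U_k'V_1V_2\Big)+E .
\end{equation}

The local energy identity is
\[
\frac d{dt}\int\Theta|V|^2=-\kappa\int\Theta|V|^2-2\int\Theta U_k'V_1V_2+\int|V|^2(U_k\Theta_x+V\cdot\nabla\Theta)-2\int\Theta V\cdot\nabla\Pi .
\]
The third integral is of type $E$, because $|U_k|\le Cm$ on the support of $\zeta$. The pressure satisfies $-\Delta\Pi=2U_k'\partial_xV_2+\partial_i\partial_j(V_iV_j)$. Write $U_k=U^1+U^2$ with $U^1=\zeta U_k$. Using $\operatorname{div}V=0$, we split $\Pi=\Pi^1+\Pi^2$, where
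\begin{align*}
-\Delta\Pi^1&=2\partial_{xy}(U^1V_2)+2\partial_{xx}(U^1V_1)+\partial_i\partial_j(V_iV_j),\\
-\Delta\Pi^2&=2\partial_x\big((U^2)'V_2\big).
\end{align*}
Since $|U^1|+|(U^2)'|\le Cm$, we have $\|\Pi^1\|+\|\nabla\Pi^2\|\le C\|mV\|+C\|V\|_\infty\|V\|$. Integrating by parts in the term with $\Pi^1$, we see that the pressure integral is also of type $E$.

Now subtract $\mu/\kappa$ times the local energy identity from \eqref{s1}. The terms with $U_k'$ cancel, and $-\mu(V_1^2-V_2^2)+\mu|V|^2=2\mu V_2^2$.
\end{proof}

\subsection{The First Stage}

\begin{lemma}\label{ignite}
Let $\tau_n=n^{-s/2}$. For large $n$,
\[
N(\tau_n)\ge c\,an^{-5},\qquad |\F_k(0)|\le Cak^{-s}(k/n)^7+Ca^2k^4\quad\text{for }2/r_0\le k\le n .
\]
\end{lemma}

\begin{proof}
The function $\Omega-\bo$ does not depend on $x$, so it is orthogonal to $\chi$. Hence
\[
\F_k(0)=ak^{-s}\Big(\frac kn\Big)^2\int\beta(x,y)\,e^{ikx/n}F(ky/n)\,dx\,dy+O(a^2k^4).
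\]
Five integrations by parts in $x$ give the upper bound. For $k=n$, the choice of $\beta_0$ gives $|\F_n(0)|\ge can^{-s}$.

Integrate Lemma \ref{signed} with $k=n$ over $[0,n^s\tau_n]=[0,n^{s/2}]$. By \eqref{final}, the final value of $\F_n$ is smaller than any power of $1/n$. Since $\|V\|_\infty\le Cn$, we obtain $can^{-s}\le Cn\cdot n^{4-s}N(\tau_n)$.
\end{proof}

\subsection{Selection of a Scale}\label{select}

Let $T=\inf\{t\ge\tau_n:N(t)\le t^P\}$. Theorem \ref{main2} asserts that $T$ is bounded below for large $n$. We have $\tau_n^{P/2}=an^{-6}$, so Lemma \ref{ignite} gives $N(\tau_n)>\tau_n^{P/2}$. Hence $T^2\ge\tau_n$.

\emph{From now on we assume, for a contradiction, that $T\to0$ along a sequence of data \eqref{data} with $n\to\infty$.} The symbol $o(\cdot)$ refers to this sequence.

We have $N(T)=T^P$ and $N(T^2)\ge T^{2P}$. Let $t_1$ maximize $N(t)/t^{2P}$ on $[T^2,T]$. Then $T^P/t_1^{2P}\ge T^{-2P}$, so $t_1\le T^{3/2}$. Put
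\[
k=\lfloor t_1^{-1/s}\rfloor,\qquad \eps=k^{4-s}N(k^{-s})=\int_0^1\|V\|^2\,dt .
\]
Since $t_1\le k^{-s}\le2t_1$, the choice of $t_1$ gives
\begin{equation}\label{growth}
\int_0^t\|V\|^2\,dt'\le(2t)^{2P}\eps\qquad\text{for }1\le t\le Tk^s,
\end{equation}
and the parameters satisfy
\begin{equation}\label{sizes}
Tk^s\ge\tfrac12T^{-1/2},\qquad k\le T^{-2/s}\le n^{1/2},\qquad T^{2P}\le\eps\le T^{P/2}.
\end{equation}
Lemma \ref{ignite} gives $\eps\ge ck^{4-s}an^{-5}$. Together with \eqref{final}, \eqref{sizes} and $A\ge100$, this implies
\begin{equation}\label{ends}
an^{10}=o(\sqrt\eps),\qquad \F_k(0)=o(\eps),\qquad \F_k(Tk^s)=o(\eps),\qquad e^{-ck}=o(\eps).
\end{equation}

We also need uniform smallness. By \eqref{energy} and Lemma \ref{basic}, $\|v\|^2$ is Lipschitz in time with constant $C$. Its maximum $S$ on $[0,T]$ therefore satisfies $T^P=N(T)\ge cS\min(S,T)$, so $S\le CT^{P/2}$. By interpolation,
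\[
\|v\|_\infty\le C\|v\|^{1/3}\|v\|_{W^{1,4}}^{2/3}\le CT^{P/12}.
\]
Lemma \ref{basic} then gives $\|\Delta\phi\|_4\le C(T^{P/120}+a)$. Since $P\ge424/s$, rescaling yields
\begin{equation}\label{small}
\|V\|_\infty\le T^2,\qquad \|\nabla V\|_4\le Ck^{1/2}(T^{P/120}+a)=o(1),\qquad\text{uniformly on }[0,Tk^s].
\end{equation}

\subsection{Concentration of the Perturbation}

\begin{lemma}\label{conc}
For fixed $\tau\ge1$ and $0<\delta<1$,
\[
\int_0^\tau\!\!\int_{|y|\ge\delta}|V|^2=o(\eps),\qquad \int_0^\tau\!\!\int_{|x|\ge\delta}V_2^2=o(\eps).
\]
\end{lemma}

\begin{proof}
In this proof, constants may depend on $\tau$ and $\delta$, and $\|\cdot\|_\tau$ denotes the space-time $L^2$ norm over $0\le t\le\tau$. By \eqref{growth} and \eqref{small},
\begin{equation}\label{disp}
\|V\|_\tau+\|y-b_k\|_\tau\le C\sqrt\eps,\qquad |y-b_k|\le\tau T^2 .
\end{equation}

\textbf{Step 1: the stream function.} Let $\Lambda=|\log\eps|^9$. We claim that
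\begin{equation}\label{stream}
\|\Phi\|_\tau\le C\sqrt\eps/\Lambda .
\end{equation}
Let $\Phi^\flat$ be the part of $\Phi$ with $x$-frequencies of size at most $\Lambda$. Since $\|\Phi-\Phi^\flat\|\le\|V\|/\Lambda$, it suffices to estimate $\Phi^\flat$. By \eqref{weak},
\[
\Phi_t+U_k\Phi_x=2\Delta^{-1}\partial_{xy}(U_k'\Phi)+\mathcal N,\qquad \|\mathcal N\|\le C\|V\|_\infty\|V\| .
\]
The linear terms preserve $x$-frequencies. Let $\hat\Phi(y)$ and $\hat g(y)$ be the coefficients of $\Phi^\flat$ and $\Delta^{-1}\partial_{xy}\Phi^\flat$ at one such frequency. Then $\hat g$ has mean zero, $\|\hat g\|\le\|\hat\Phi\|$ and $\|\hat g'\|\le\Lambda\|\hat\Phi\|$. Hence $\|\hat g\|_\infty^2\le2\Lambda\|\hat\Phi\|^2$. Splitting the integral at $|y|=1/\Lambda$ gives $\|U_k'\hat g\|\le C\Lambda^s\|\hat\Phi\|$.

An $L^2$ energy estimate, together with $\|\Phi(0)\|\le Cak^3$, now gives
\[
\|\Phi^\flat(t)\|\le Ce^{C\Lambda^s}\big(an^2+T^2\sqrt\eps\big)\qquad\text{for }t\le\tau .
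\]
Because $9s<1$, we have $\Lambda e^{C\Lambda^s}\le T^{-1}\le n$ for large $n$. Now \eqref{stream} follows from \eqref{ends}.

\textbf{Step 2: away from the line.} On $\{|y|\ge\delta/4\}$, the rescaled profile $-U_k'$ is Lipschitz uniformly in $k$. By \eqref{disp}, \eqref{ends} and Lemma \ref{basic}, the space-time $L^2$ norm of $\Delta\Phi$ over $\{|y|\ge\delta/2\}$ is at most $C\sqrt\eps$. Let $\rho(y)$ be a cutoff supported in this set and equal to $1$ for $|y|\ge\delta$. Integration by parts gives
\[
\|\rho V\|_\tau^2\le C\|\Phi\|_\tau\big(\|\rho\Delta\Phi\|_\tau+\|V\|_\tau\big)\le C\eps/\Lambda .
\]
This proves the first assertion.

\textbf{Step 3: along the line.} Let $L=\delta/4$, and choose $h\le L$ so that $|U_\infty|\le L/(8\tau)$ for $|y|\le2h$. Cover
\[
\Sigma=\{|x|\ge\delta/2,\ |y|\le h/8\}
\]
by $O(k)$ horizontal translates of $\mathcal R'$ centered in $\Sigma$, such that the corresponding translates of $\mathcal R$ have bounded overlap. These rectangles avoid the initial bump, whose rescaled diameter is $O(k/n)$.

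The rescaled profile $k^{-s}\Omega(y/k)$ is bounded in $L^4(-h,h)$. By \eqref{small}, the other hypotheses of Proposition \ref{laminar} also hold for large $n$. Summing the squares of its conclusion and using \eqref{disp}, we get
\[
\|\mathbf 1_\Sigma\,\partial_xV_2\|_\tau\le C|\log\eps|^8\sqrt\eps+C\sqrt k\,\eps\le C|\log\eps|^8\sqrt\eps .
\]
Let $\rho$ be a cutoff supported in $\Sigma$ and equal to $1$ on $\{|x|\ge\delta,\ |y|\le h/16\}$. Since $V_2=\Phi_x$,
\[
\|\rho V_2\|_\tau^2\le C\|\Phi\|_\tau\big(\|\rho\,\partial_xV_2\|_\tau+\|V\|_\tau\big)\le C\eps/|\log\eps| .
\]
Together with the first assertion, applied with $h/16$ in place of $\delta$, this completes the proof.
\end{proof}

\subsection{Proof of Theorem \ref{main2}}

We continue under the assumption of Section \ref{select}. Fix $\tau\ge1$ and $h\in(0,1)$. Below, the constants $C$ are independent of $\tau$ and $h$, while the $o(\eps)$ terms may depend on them. By \eqref{growth},
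\begin{equation}\label{tail}
\int_0^{Tk^s}e^{-\kappa t}\|V\|^2dt\le C\eps,\qquad \int_\tau^{Tk^s}e^{-\kappa t}\|V\|^2dt\le Ce^{-\kappa\tau/2}\eps .
\end{equation}

\textbf{Step 1: the total forcing is negligible.} Since $\delta$ is arbitrary in Lemma \ref{conc}, both $mV$ and $(e^{ix}\zeta(y)-1)V_2$ have space-time $L^2$ norm $o(\sqrt\eps)$ on $[0,\tau]$. Integrate Lemma \ref{signed} over $[0,Tk^s]$, and use \eqref{ends}, \eqref{small} and \eqref{tail}. We obtain
\begin{equation}\label{c1}
\Big|\int_0^\tau e^{-\kappa t}\int(\mu V_2^2+V_1V_2)\Big|\le Ce^{-\kappa\tau/2}\eps+o(\eps).
\end{equation}

\textbf{Step 2: the Reynolds stress is negligible.} On the original torus, let $\xi$ be the odd piecewise linear function that equals $y$ on $[0,h/k]$, decreases to $0$ on $[h/k,2h/k]$, and vanishes for larger $y$. Then $|\xi'|\le1$ and $|\xi/U|\le C(h/k)^s$. For large $n$ and $t\le T$, the function $B_\xi$ is supported in $|y|\le r_0/2$. Hence \eqref{fold} and \eqref{arnold} give
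\[
\int|B_\xi|\le C(h/k)^s(\|v\|^2+R^2).
\]
Define
\[
I(t)=\int_0^t\!\!\int\xi'(y/k)\,V_1V_2 .
\]
By \eqref{growth} and \eqref{ends}, $k^{4-2s}R(t/k^s)^2=o(\eps)$ uniformly for $t\le\tau$. Integrating \eqref{Bxi} and rescaling, we find
\[
|I(t)|\le Ch^s\|V(t)\|^2+o(\eps)\qquad\text{for }t\le\tau .
\]
We also have $|I(\tau)|\le(2\tau)^{2P}\eps$ by \eqref{growth}.

The factor $\xi'(y/k)$ equals $1$ for $|y|<h$, so Lemma \ref{conc} allows us to insert it in $\int V_1V_2$ at a cost of $o(\eps)$. Integrating by parts in time and using \eqref{tail},
\begin{equation}\label{c2}
\begin{aligned}
\Big|\int_0^\tau e^{-\kappa t}\int V_1V_2\Big|&\le e^{-\kappa\tau}|I(\tau)|+\kappa\int_0^\tau e^{-\kappa t}|I|\,dt+o(\eps)\\
&\le C\big(e^{-\kappa\tau/2}+h^s\big)\eps+o(\eps).
\end{aligned}
\end{equation}

\textbf{Step 3: contradiction.} Proposition \ref{equi} gives $\eps\le4\int_0^1\|V_2\|^2dt+o(\eps)$. Combining this with \eqref{c1} and \eqref{c2}, dividing by $\eps$ and letting $n\to\infty$, we arrive at
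\[
\tfrac14|\mu|e^{-\kappa}\le C\big(e^{-\kappa\tau/2}+h^s\big).
\]
Since $\mu\ne0$, this fails for large $\tau$ and small $h$. Hence $T$ is bounded below, which proves Theorem \ref{main2}. \qed

\subsection{Proof of Theorem \ref{main1}}

Take $A=100$, and let $\Omega_n$ be Fej\'er means of $\bo$ of sufficiently high degree, tending to infinity with $n$. The corresponding solutions $u^n$ of Theorem \ref{main2} satisfy $\omega^n(0)\to\bo$ in $L^p$ for all $p<1/s$.

The velocities $u^n$ are bounded in $L^\infty_tW^{1,4}$, and $\partial_tu^n$ is bounded in $L^\infty_tL^4$. A subsequence therefore converges locally uniformly to a weak solution $u$ with $u(0)=\bar u$. Conservation of energy and the lower bound in Theorem \ref{main2} pass to the limit. This gives (3).

The vorticity $\omega\in L^\infty_tL^4$ solves a transport equation with a divergence-free field in $L^\infty_tW^{1,4}$. By \cite{DL} it is a renormalized solution, so its distribution function is constant in time. This gives (2).

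Finally, let $1<p<1/s$ and $t_n\to t$. Then $\omega^n(t_n)\rightharpoonup\omega(t)$ in $L^p$, and $\|\omega^n(t_n)\|_p\to\|\bo\|_p=\|\omega(t)\|_p$. By uniform convexity the convergence is strong. Hence $\omega^n\to\omega$ in $L^p$, locally uniformly in time, which gives (1). \qed

\appendix
\section{Useful Technical Results}

\begin{lemma}[The adjoint wave]\label{mode}
There are $\kappa>0$, $\mu\in\R\setminus\{0\}$ and $F\in W^{2,4}(\R;\mathbb C)$ such that, with $Z=U_\infty+i\kappa$,
\[
(Z^2F')'=Z^2F,\qquad F(0)=1,\qquad F'(0)=i\mu,\qquad |F|+|F'|\le Ce^{-|y|/2}.
\]
In particular, $F'=i\mu+O(|y|^\alpha)$ near $0$.
\end{lemma}

\begin{proof}
On $y>0$, the function $f=ZF$ must solve Rayleigh's equation $f''=(1+U_\infty''/Z)f$. We have $|U_\infty''/Z|\le sy^{-2}$ for all $\kappa\ge0$. The usual Volterra equation therefore gives a unique solution with $e^yf\to1$ and $e^yf'\to-1$ at infinity. It depends continuously on $\kappa\in[0,\infty]$ in $C^1_{\rm loc}(0,\infty)$, and equals $e^{-y}$ at $\kappa=\infty$.

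For $\kappa>0$, the pair $F=f/Z$, $G=Z^2F'$ extends to $y=0$ through the system
\begin{equation}\label{sys}
F'=G/Z^2,\qquad G'=Z^2F .
\end{equation}
Multiplying the second equation by $\overline F$ and integrating gives
\[
\kappa^2F'(0)\overline{F(0)}=\int_0^\infty Z^2\big(|F'|^2+|F|^2\big)\,dy .
\]
The right-hand side has negative imaginary part. Hence $\lambda(\kappa)=F'(0)/F(0)$ is a well-defined continuous function, and $\operatorname{Im}\lambda\ne0$. We show that $\operatorname{Re}\lambda$ changes sign.

As $\kappa\to\infty$, we have $Z^2/(i\kappa)^2\to1$ uniformly on $[0,1]$, so $\lambda\to-1$.

Now let $\kappa\to0$. Since $|Z|$ is increasing, $|Z(y)|^2\int_y^{1/2}|Z|^{-2}\le\frac12$. By \eqref{sys}, on $[0,\frac12]$,
\[
|G'|\le C|F(\tfrac12)|+\tfrac12\sup_{[0,1/2]}|G| .
\]
Thus $G$ is bounded and Lipschitz on $[0,\frac12]$ uniformly in $\kappa$, and it converges uniformly there to the solution $G_0$ for $\kappa=0$. At $\kappa=0$, the functions $F$ and $G$ are real and have opposite signs for large $y$. By \eqref{sys}, both increase in absolute value as $y$ decreases. Therefore $G_0(0)\ne0$.

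We have $F(0)=F(\frac12)-\int_0^{1/2}G/Z^2$ and $F'(0)=-G(0)/\kappa^2$. Substitute $|U_\infty|=\kappa r$ in the integral, and put $\nu=1/\alpha-1\in(0,1)$. Dominated convergence gives
\[
\frac1{\lambda(\kappa)}=\alpha^\nu\kappa^{1/\alpha}\big(J+o(1)\big),\qquad J=\int_0^\infty\frac{r^\nu\,dr}{(r-i)^2}.
\]
The change of variables $r\mapsto1/r$ on $(0,1)$ shows that
\[
\operatorname{Re}J=\int_1^\infty\frac{r^2-1}{(r^2+1)^2}\,(r^\nu-r^{-\nu})\,dr>0 .
\]
Hence $\operatorname{Re}\lambda>0$ for small $\kappa$.

Choose $\kappa$ with $\lambda(\kappa)=i\mu$ purely imaginary. Normalize $F(0)=1$, and set $F(-y)=\overline{F(y)}$. The result is a $C^1$ solution on $\R$, and its regularity follows from \eqref{sys}.
\end{proof}

\begin{lemma}[Persistence of Gevrey regularity]\label{gevrey}
If $\omega(0)$ is of Gevrey class $5/4$ on a square torus, then $u$ and $y-b$ are of Gevrey class $5/4$ in space, uniformly on bounded time intervals.
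\end{lemma}

\begin{proof}
By \cite{KV}, a solution of the Euler equations on the three-dimensional torus with Gevrey data remains in the same Gevrey class, locally uniformly in time, as long as it is smooth. Rescale to period $2\pi$, and apply this to the global smooth solutions $(u_1,u_2,\sin b)$ and $(u_1,u_2,\cos b)$.
\end{proof}

\begin{lemma}[Interpolation]\label{bernstein}
Suppose that $|f^{(j)}|\le K_0^j(j!)^{3/2}$ on an interval $I$ for all $j\ge1$. Then for $0<\eps<\frac12$,
\[
\|f'\|_{L^\infty(I)}\le C|\log\eps|^4\|f\|_{L^2(I)}+C\eps,\qquad C=C(K_0,|I|).
\]
\end{lemma}

\begin{proof}
Let $m\ge2$, and let $I'\subset I$ be any interval of length $\rho=cm^{-1/2}$, where $c=\min(|I|,1/(4K_0))$. Let $Q$ be the Taylor polynomial of $f$ of degree $m-1$ at a point of $I'$. Then $|f-Q|+|f'-Q'|\le C2^{-m}$ on $I'$. The Markov and Nikolskii inequalities give
\[
\|Q'\|_{L^\infty(I')}\le C_0m^3\rho^{-3/2}\|Q\|_{L^2(I')}.
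\]
Hence $\|f'\|_{L^\infty(I)}\le Cm^4(\|f\|_{L^2(I)}+2^{-m})$. Take $m=\lceil4|\log\eps|\rceil$.
\end{proof}

\end{document}
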